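\documentclass[reqno,10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\lsm}{\lesssim}
\newcommand{\jx}{\langle x\rangle}
\newcommand{\jxi}{\langle\xi\rangle}
\newcommand{\jeta}{\langle\eta\rangle}
\newcommand{\An}{\mathcal A}
\newcommand{\cN}{\mathcal N}
\newcommand{\cL}{\mathcal L}
\newcommand{\cE}{\mathcal E}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\sH}{\mathsf H}
\newcommand{\sM}{\mathsf M}
\newcommand{\sm}{\mathsf m}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\re}{\operatorname{Re}}

\title[Euler-Poisson with trapped oscillations]{Global regularity without time decay for the two and three dimensional Euler-Poisson system with trapped plasma oscillations}
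\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
The Euler-Poisson system governs a compressible electron fluid moving through fixed ions. For a uniform ion background, small irrotational perturbations disperse like Klein-Gordon waves, and the construction of global smooth solutions rests on this decay. A non-uniform background can trap plasma oscillations. In two dimensions every net deficit of ions does so, and the linear flow then does not decay at all. We prove that small irrotational perturbations are nevertheless global and smooth, in dimensions two and three, near any localized equilibrium whose sound rays escape to infinity. The equilibrium may be large. We assume no damping, no symmetry and no spectral condition. For isothermal electrons every positive localized ion profile is allowed. The proof replaces decay in time by conservation of energy, decay in space and the escape of high frequencies.
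\end{abstract}

\maketitle

\section{Introduction}

On the time scale of the electrons, the ions of a plasma or the donors of a semiconductor may be regarded as a fixed charge distribution $b(x)>0$, called the doping profile. In suitable units the electron density $n$, the velocity $v$ and the electric potential $\phi$ satisfy
\begin{align}\label{EP}
\begin{cases}
\partial_t n+\nabla\cdot(nv)=0,\\
n(\partial_t v+v\cdot\nabla v)+\nabla p(n)=n\nabla\phi,\\
\Delta\phi=n-b(x),
\end{cases}
\qquad (t,x)\in[0,\infty)\times\R^d .
\end{align}
In this paper $d=2$ or $3$, the pressure $p\in C^\infty(0,\infty)$ has $p'>0$, and $b-1$ is a Schwartz function of arbitrary size. We consider irrotational flows, a class which the evolution preserves.

In the absence of the electric field, arbitrarily small smooth disturbances can form singularities, as Sideris \cite{Si} showed. Guo \cite{Guo} discovered that the field prevents this when $b\equiv1$ and $d=3$. The linearized system is then a Klein-Gordon equation, its solutions decay like $t^{-d/2}$, and Shatah's normal form \cite{Sh} removes the quadratic terms. Neutrality of the perturbation was later shown to be unnecessary \cite{GMP}. For $d=2$ the decay is not integrable. Jang, Li and Zhang \cite{JLZ} constructed global solutions in this case from prescribed scattering data, Jang \cite{J} treated radial data, and Ionescu and Pausader \cite{IP} and Li and Wu \cite{LW} solved the Cauchy problem. See \cite{GHZ} for $d=1$ and \cite{HY} for weakly decaying data. In all these works the background is uniform, and the high order energy estimate is closed by time decay or time integrability of the solution.

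For non-constant $b$, global smooth solutions have been obtained with the help of friction or viscosity; see for instance \cite{GS,TWW}. Without dissipation there are global weak solutions in spherical symmetry \cite{CHWY}. Without pressure, a non-constant profile leads to blowup of small perturbations already for $d=1$ \cite{Ro}.

The main obstacle to extending Guo's theorem is that the linearized system can have localized time-periodic solutions with frequency below the plasma frequency. Their number can be arbitrarily large. For $d=2$ they are present as soon as $\int(b-1)\,dx<0$, however small $b-1$ may be (Remark \ref{rem_modes}). Such internal modes have been studied for semilinear Klein-Gordon equations since the work of Soffer and Weinstein \cite{SW}; see \cite{BC,LP} and the recent papers \cite{CDKP,KG2}. Under spectral hypotheses and a Fermi golden rule the modes decay, but very slowly. In the semilinear case small solutions are at least global, by conservation of energy. For a quasilinear system the energy is far too weak to exclude shocks by itself, and the existence of the solution is the first thing in question.

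We show that no information about these modes is needed. Small irrotational perturbations stay smooth for all time, provided only that the rays of geometric acoustics escape to infinity. For isothermal electrons the rays are straight lines, so there is no condition at all. We also show that the solution converges to a free Klein-Gordon wave outside every cone $|x|\le\kappa t$. We know of no earlier global regularity theorem for an undamped quasilinear hyperbolic system which allows arbitrary internal modes.

The idea of using rotation vector fields to trade decay in time for decay in space comes from Keel, Smith and Sogge \cite{KSS}; see also \cite{ZZ}. In those works the high order energies stay bounded. Here we have to allow the trapped part to act as a source for all time, so that these energies may grow. The proof has four steps.

\texttt{Step 1}. Normal form. Using the momentum as an unknown puts the nonlinearity in divergence form. Shatah's transformation makes it cubic, up to linear terms which are localized in space.

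\texttt{Step 2}. Angular regularity. We prove an estimate for the free Klein-Gordon equation with a source which does not decay in time. It shows that a large number of angular derivatives have $L^2$ norm $O(R^{0.55})$ on $|x|\sim R$, uniformly in time. By interpolation with the conserved energy, the first few angular derivatives are almost bounded in $L^2$.

\texttt{Step 3}. Decay in space. For $d=2$, Step 2 gives a pointwise bound slightly worse than $|x|^{-1/2}$, whose square is not integrable along rays. On an annulus, however, the equation is nearly one dimensional. The one dimensional Strichartz estimate improves the bound to $|x|^{-0.72}$ on average over time intervals of length $|x|$. Gains of this kind from angular regularity are familiar from \cite{St}.

\texttt{Step 4}. Escape of high frequencies. We estimate the energy above a frequency $\lambda$ in the ball of radius $T=\lambda^N$. We use an escape function as in \cite{Doi}, a modified energy as in \cite{HITW}, and a phase space weight which discounts outgoing waves emitted more than a time $T$ earlier. Errors made near the origin are absorbed. Errors made at distance $T$ or more are bounded by the conserved energy times a negative power of $T$. This gives local smoothness, uniformly in time, and closes the argument.

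\medskip
\noindent\textbf{Organization of the paper}. The results are stated in Section \ref{sec_main}. Section \ref{sec_red} reduces global existence to three a priori estimates and carries out Step 1. Steps 2 and 3 occupy Section \ref{sec_decay}, and Step 4 occupies Sections \ref{sec_high} and \ref{sec_energy}. The proofs are completed in Section \ref{sec_end}.

\section{Reformulation and main results}\label{sec_main}

By scaling we assume $p'(1)=1$. Let $h(n)=\int_1^n p'(s)s^{-1}ds$. An equilibrium is a solution $(\bar n,0,\bar\phi)$ with
\[
\bar\phi=h(\bar n),\qquad \Delta\bar\phi=\bar n-b .
\]
There is exactly one with $\bar n-1$ in the Schwartz class. Indeed, the constants $h(\inf b)$ and $h(\sup b)$ are a subsolution and a supersolution. The resulting solution satisfies $(-\Delta+W)\bar\phi=b-1$ with $\inf W>0$, and the maximum principle gives rapid decay and uniqueness.

The sound speed of the equilibrium is $\bar c=\sqrt{p'(\bar n)}$. We call the equilibrium \emph{nontrapping} if $|x(s)|\to\infty$ as $s\to\pm\infty$ along every integral curve of
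\[
\sH=\bar c\,\hat\xi\cdot\nabla_x-|\xi|\nabla\bar c\cdot\nabla_\xi,\qquad \hat\xi=\xi/|\xi| .
\]
Since $\sH(x\cdot\xi)=|\xi|(\bar c-x\cdot\nabla\bar c)$, it is sufficient that $x\cdot\nabla\bar c<\bar c$.

Let $\Lambda=(1-\Delta)^{1/2}$, and let $\Pi=\nabla\Delta^{-1}\nabla\cdot$ be the projection onto gradient fields. Set
\[
\rho=n-\bar n,\qquad E=\nabla(\phi-\bar\phi),\qquad U=v+i\Lambda E .
\]
Then $\rho=\nabla\cdot E$, $E-\nabla\rho=\Lambda^2E$ and $\partial_tE=-\Pi(nv)$. The system becomes
\begin{align}\label{eqU}
(\partial_t+i\Lambda)U=\cN:=-\nabla\Bigl(\tfrac12|v|^2+h(n)-h(\bar n)-\rho\Bigr)-i\Lambda\Pi\bigl((n-1)v\bigr).
\end{align}
Note that $\cN$ contains linear terms, and that they are not small.

We write $\Omega$ for the Lie derivatives along the rotation fields $x_i\partial_j-x_j\partial_i$. On tensors they differ from the componentwise derivatives by constant matrices. They commute with $\nabla$, $\Lambda$ and $\Pi$. The symbol $\Omega^{\le j}f$ stands for all $\Omega^\beta f$ with $|\beta|\le j$.

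\begin{thm}\label{thm1}
There is an integer $N$ with the following property. Let $d\in\{2,3\}$ and suppose that the equilibrium is nontrapping. Then there are $\eps_0,C>0$ such that, if $v(0)$ and $E(0)$ are curl free and
\begin{align}\label{data}
\eps:=\sum_{|\alpha|+|\beta|\le N}\|\partial^\alpha\Omega^\beta U(0)\|_{L^2}\le\eps_0,
\end{align}
the system \eqref{EP} has a unique global solution with $U\in C([0,\infty);H^N)$. For all $t\ge0$,
\begin{align}\label{bound}
\|U(t)\|_{L^2}+\sum_{|\alpha|\le10}\bigl\|\jx^{\frac{d-1}2-\frac1{10}}\partial^\alpha U(t)\bigr\|_{L^\infty}\le C\eps .
\end{align}
\end{thm}

\begin{thm}\label{thm2}
For each solution in Theorem \ref{thm1} there is a unique $U_+\in L^2$ such that
\[
\lim_{t\to\infty}\|U(t)-e^{-it\Lambda}U_+\|_{L^2(|x|\ge\kappa t)}=0\qquad\text{for every }\kappa>0 .
\]
\end{thm}

When $p(n)=n$ we have $\bar c\equiv1$, which gives the following.

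\begin{cor}
For the isothermal pressure law, Theorems \ref{thm1} and \ref{thm2} hold for every doping profile $b>0$ with $b-1$ in the Schwartz class.
\end{cor}

\begin{rem}\label{rem_modes}
The nontrapping condition concerns only high frequencies, and it does not exclude trapped oscillations. On gradient fields the linearized system is $\partial_t^2E+L_1L_2E=0$, where $L_1=\Pi\bar n$ and $L_2=1-\nabla h'(\bar n)\nabla\cdot$. Its Rayleigh quotient is $\langle L_2E,E\rangle/\langle L_1^{-1}E,E\rangle$. Since $L_2\ge1$ and $L_1^{-1}-1$ is compact from $H^1$ to $L^2$, the spectrum below $1$ is discrete. Since $L_1^{-1}\ge2-L_1$, the number of eigenvalues in $(0,1)$ is at least the dimension of any space of gradient fields on which
\[
\int h'(\bar n)(\nabla\cdot E)^2+(\bar n-1)|E|^2\,dx
\]
is negative definite. A wide depression of $\bar n$ thus carries arbitrarily many modes. For $d=2$, take $E=\nabla\bigl(x_1\zeta(\log\jx/L)\bigr)$ with a cutoff $\zeta$ equal to $1$ near $0$. As $L\to\infty$ the integral tends to $\int(\bar n-1)=\int(b-1)$. So there is a mode whenever $\int(b-1)<0$.
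\end{rem}

\begin{rem}
The norm in \eqref{data} is finite for all Schwartz data $(\rho,v)$ if $d=3$, and for those with $\int\rho=0$ if $d=2$. Our $N$ is very large. We do not prove that the part of the solution in $|x|=o(t)$ decays, and we do not know whether the nontrapping condition is necessary.
\end{rem}

\section{Reduction of the problem and the normal form}\label{sec_red}

In the unknowns $(\rho,v,E)$ the system is symmetrizable hyperbolic, up to nonlocal terms of order zero. By the standard local theory \cite{Ka,Ma} it has a unique $H^N$ solution. This solution continues as long as $n$ stays in a compact subset of $(0,\infty)$ and $(\rho,v)$ stays bounded in $W^{1,\infty}$. Each $\Omega^\beta U$ solves the linearized system with a source built from lower order rotation derivatives. By induction, $\Omega^\beta U\in C_tH^{N-2|\beta|}$ on the interval of existence for $|\beta|\le N/4$.

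We work on an interval $[0,T_*]$ on which $|\rho|\le\frac12\inf\bar n$. The energy
\[
\int\Bigl(\tfrac12n|v|^2+\int_{\bar n}^{n}\bigl(h(s)-h(\bar n)\bigr)ds+\tfrac12|E|^2\Bigr)dx
\]
has derivative $\int nv\cdot\bigl(\partial_tv+\nabla(\frac12|v|^2+h(n)-h(\bar n))-E\bigr)dx=0$. It is comparable to $\|U\|_{L^2}^2$. Hence
\begin{align}\label{energy}
\|U(t)\|_{L^2}\lsm\eps .
\end{align}

We fix, in this order, a large integer $k$, a small $\delta>0$, an even integer $M\ge1/\delta$, an integer $N_1\ge10kM/\delta$, and $N=11N_1$. All are absolute constants. Implicit constants may depend on them and on $p$ and $b$, but never on $T_*$. In a factor $R^{C\delta}$, the constant $C$ is independent of all these parameters.

Let $\An_R=\{R\le\jx<2R\}$ for dyadic $R\ge1$. Put $\sigma=0.55$ and $a=0.72$, and define
\begin{align*}
X_1&=\sup_t\|\jx^{-1}U(t)\|_{H^{N_1}},\\
X_2&=\sup_{t,R}R^{-\sigma}\|\Omega^{\le M}U(t)\|_{L^2(\An_R)},\\
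X_3&=\sup_R\sup_{|I|\le R}R^{a-\frac14}\|U\|_{L^4(I;L^\infty(\An_R))}.
\end{align*}
All times $t$ and intervals $I$ lie in $[0,T_*]$. Let $X'=\eps+X_1+X_2$ and $X=X'+X_3$. Theorem \ref{thm1} is a consequence of the following estimates.

\begin{prop}\label{prop_main}
If $X$ is sufficiently small, then
\begin{align}
X_1&\lsm\eps,\label{X1}\\
X_2&\lsm\eps+X_1+X^2,\label{X2}\\
X_3&\lsm X'+X^2.\label{X3}
\end{align}
\end{prop}

Until the end of Section \ref{sec_energy} we assume that $X>0$ is small. We write $f=O_q(\omega)$ if
\[
\|\partial^\alpha f(t)\|_{L^q(\An_R)}\lsm R^{C\delta}\omega(t,R)\qquad\text{for all }t\text{ and }R .
\]
For $f=U$ we require this for $|\alpha|\le2k$. Each operation below uses up an absolute number of derivatives, and we perform a fixed number of operations. We take $k$ so large that at least $k$ derivatives always remain.

We have $\|\Omega^{\le M}U\|_{H^{N_1-M}(\An_R)}\lsm X_1R^{M+1}$. Interpolating this with \eqref{energy} and with the definition of $X_2$, and then interpolating on spheres, we get
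\begin{align}\label{U2}
U=O_2(X'),\qquad \Omega^{\le M}U=O_2(X'R^\sigma),\qquad \Omega^{\le4}U=O_2(X').
\end{align}
Sobolev's inequality in polar coordinates now gives
\begin{align}\label{Upt}
U=O_\infty\bigl(X'R^{-(d-1)/2}\bigr).
\end{align}

To make use of $X_3$ we introduce an envelope for $U$:
\[
u(t,x)=\sum_R\Bigl(\frac R{\jx}\Bigr)^{\frac14}\Bigl(1+\frac{\jx}R\Bigr)^{-\frac12}u_R(t),\qquad u_R(t)=R^{-a}+X^{-1}\|U(t)\|_{L^\infty(\An_R)} .
\]
We denote its value at $\jx=R$ by $u(t,R)$. The sum converges because $u_R\lsm R^{-2/5}$ by \eqref{Upt}. As functions of $|x|$, $\jx^{1/4}u$ is nonincreasing and $\jx^{3/4}u$ is nondecreasing. Moreover $|\partial_x^\alpha u|\lsm\jx^{-|\alpha|}u$ and
\begin{align}\label{env}
\jx^{-\frac34}\lsm u\lsm\jx^{-\frac14},\qquad \|u(\cdot,x)\|_{L^4(I)}\lsm\jx^{\frac14-a}\quad\text{if }|I|\le\jx .
\end{align}
For the last bound, note that $\|u_R\|_{L^4(I)}\lsm\max(R,\jx)^{1/4}R^{-a}$, and sum using $\frac12<a<\frac34$. Clearly $|U|\lsm Xu$. Interpolation with $X_1$ improves this to $U=O_\infty(Xu)$.

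We combine these bounds by writing $f=O_*(\omega)$ when
\[
f=O_2(\omega),\qquad f=O_\infty(u\omega),\qquad \Omega^{\le M}f=O_2(R^\sigma\omega).
\]
Thus $U$, $\rho$, $v$ and $E$ are $O_*(X)$. Call a smooth function of $(x,\rho,v,E)$ \emph{localized} if it is of Schwartz class in $x$ and vanishes when $(\rho,v,E)=0$. A localized term is $O_*(X_1R^{-20})$. In the next lemma the weights $\omega_j$ are constant multiples of $1$ or $u$.

\begin{lem}\label{lem_calc}
\emph{(i)} Let $B$ be a rotation covariant bilinear Fourier multiplier whose symbol is smooth, with each derivative of polynomial growth. If $f=O_*(\omega_1)$ and $g=O_*(\omega_2)$, then
\[
B(f,g)=O_*(u\,\omega_1\omega_2),\qquad \Omega^{\le M}B(f,g)=O_1(R^\sigma\omega_1\omega_2).
\]
\emph{(ii)} If $\Psi$ is smooth and $\Psi(0)=0$, then $\Psi(\rho)=O_*(X)$.

\noindent\emph{(iii)} The operator $\Pi$ preserves the class $O_*(u)$ and maps $O_2(R^{-10})$ into $O_2(R^{-1})$. The operator $\Pi\nabla\cdot$ preserves $O_2(u^2)$.
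\end{lem}

\begin{proof}
For a suitable even integer $J$ we can write
\[
B(f,g)(x)=\iint K(y,z)\,\Lambda^Jf(x-y)\,\Lambda^Jg(x-z)\,dy\,dz,\qquad |K|\lsm\langle y\rangle^{-100}\langle z\rangle^{-100}.
\]
Hence $B$ satisfies H\"older's inequality in the classes $O_q$. By covariance, $\Omega$ acts on $B$ by the Leibniz rule. For $0\le j\le M$, the Gagliardo-Nirenberg inequalities on spheres give
\[
\Omega^{\le j}f=O_2(R^{\sigma j/M}\omega_1),\qquad \Omega^{\le j}f=O_{2M/j}(u^{1-j/M}R^{\sigma j/M}\omega_1).
\]
Multiplying by the corresponding bounds for $\Omega^{\le M-j}g$ proves (i). Part (ii) is Moser's inequality on spheres, since $\partial^\alpha\Psi(\rho)$ is a smooth function, vanishing at zero, of the bounded quantities $\partial^{\alpha'}\rho$, $\alpha'\le\alpha$.

The kernel of $\Pi\Lambda^{-10}$ is $O(\jx^{-d})$. Therefore
\[
\|\Pi f\|_{L^q(\An_R)}\lsm\log(2R)\sum_{R'}\min\Bigl\{\Bigl(\frac{R'}R\Bigr)^{d-\frac dq},\Bigl(\frac R{R'}\Bigr)^{\frac dq}\Bigr\}\|\Lambda^{10}f\|_{L^q(\An_{R'})}.
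\]
For $\Pi\nabla\cdot$ the kernel is $O(\jx^{-d-1})$, and the terms with $R'\le R$ gain a further factor $R'/R$. Part (iii) follows with $q=2,\infty$ from the two monotonicity properties of $u$.
\end{proof}

Applying the lemma to \eqref{eqU}, we find
\begin{align}\label{Nbd}
\cN=O_*(Xu).
\end{align}

We write $f^+=f$ and $f^-=\bar f$. For signs $\iota,\iota'$ let
\[
\Phi_{\iota\iota'}(\eta,\xi)=\langle\xi+\eta\rangle-\iota\jeta-\iota'\jxi .
\]
Since $|\langle\xi+\eta\rangle-\jxi|\le|\eta|$ and $\jeta-|\eta|\ge(2\jeta)^{-1}$, and likewise with $\xi$ and $\eta$ exchanged,
\begin{align}\label{phase}
|\Phi_{\iota+}|\ge\frac1{2\jeta},\qquad \Phi_{\iota-}\ge\max\Bigl\{\frac1{2\jxi},\jxi-\jeta\Bigr\}\gtrsim\frac{\jxi}{\jeta^2}.
\end{align}

\begin{lem}\label{lem_nf}
There is a gradient field $V$ such that
\begin{align}\label{eqV}
(\partial_t+i\Lambda)V=\Pi(\nabla\cdot F+\cL),
\end{align}
where $\|\Omega^{\le M}V(0)\|_{L^2}\lsm\eps$ and
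\begin{gather*}
V-U=O_*\bigl((X_1+X^2)u\bigr),\qquad \cL=O_*(X_1R^{-20}),\\
F=O_*(X^2u^2),\qquad \Omega^{\le M}F=O_1(X^2R^\sigma u).
\end{gather*}
\end{lem}

\begin{proof}
Since $\nabla p(\bar n)=\bar n\nabla\bar\phi$, the momentum equation reads
\[
\partial_t(nv)=-\nabla\cdot(nv\otimes v)-\nabla(p(n)-p(\bar n))+\rho\nabla\bar\phi+\bar nE+\rho E .
\]
Also $\rho E=\nabla\cdot(E\otimes E)-\frac12\nabla|E|^2$. It follows that $\tilde U=\Pi(nv)+i\Lambda E$ solves
\[
(\partial_t+i\Lambda)\tilde U=\Pi(\nabla\cdot\Sigma+\cL),
\]
where $\cL$ consists of localized terms and their first derivatives, and
\[
\Sigma=E\otimes E-(1+\rho)v\otimes v-\bigl(\tfrac12|E|^2+p(1+\rho)-p(1)-\rho\bigr)\mathrm{Id}.
\]
The quadratic part $\Sigma_2$ of $\Sigma$ is a sum of covariant bilinear multipliers applied to the pairs $(U^\iota,U^{\iota'})$. Multiply their symbols by $i/\Phi_{\iota\iota'}$ and call the resulting operators $B_{\iota\iota'}$. By \eqref{phase}, Lemma \ref{lem_calc} applies to them. Set
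\[
V=U+\Pi\Bigl((n-1)v+\nabla\cdot\sum_{\iota,\iota'}B_{\iota\iota'}(U^\iota,U^{\iota'})\Bigr).
\]
Then \eqref{eqV} holds with
\[
F=\Sigma-\Sigma_2+\sum_{\iota,\iota'}\bigl(B_{\iota\iota'}(\cN^\iota,U^{\iota'})+B_{\iota\iota'}(U^\iota,\cN^{\iota'})\bigr).
\]
Each term of $F$ is a bilinear expression in one factor $O_*(Xu)$ and one factor $O_*(X)$. The bounds follow from Lemma \ref{lem_calc} and, at $t=0$, from \eqref{data}.
\end{proof}

\section{Angular regularity and decay in space}\label{sec_decay}

Here we prove \eqref{X2} and \eqref{X3}. Let $P_\lambda$, $\lambda\in2^{\mathbb Z}$, be the Littlewood-Paley projections. We use the dispersive estimate and the one dimensional Strichartz estimate (see \cite[Chapter 2]{NS}):
\begin{align}
\|e^{-it\Lambda}P_\lambda f\|_{L^\infty}&\lsm\langle\lambda\rangle^{\frac d2+1}|t|^{-\frac d2}\|f\|_{L^1},\label{disp}\\
\|e^{\pm it\langle\partial_r\rangle}f\|_{L^4_tL^\infty_r(\R\times\R)}&\lsm\|f\|_{H^1(\R)}.\label{stri}
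\end{align}
We also use the local smoothing estimate
\begin{align}\label{smooth}
\|e^{it\Lambda}P_\lambda f\|_{L^2(\R\times\An_R)}\lsm(R\langle\lambda\rangle/\lambda)^{1/2}\|f\|_{L^2}.
\end{align}
It follows by splitting $\hat f$ into sectors $|\xi_j|\sim|\xi|$ and applying Plancherel's theorem in $t$ and the variables other than $x_j$.

The next lemma allows a source which does not decay in time.

\begin{lem}\label{lem_lin}
Suppose $|\partial^\alpha\sm(\xi)|\lsm_\alpha|\xi|^{1-|\alpha|}\jxi^{-10}$ for all $\alpha$. Let $f(s)$ be supported in $\An_{R'}$, and put $[f]_q=\sup_{|I|\le R'}R'^{-1/2}\|f\|_{L^2(I;L^q)}$. Then, uniformly in $t$,
\[
D:=\Bigl\|\int_0^te^{-i(t-s)\Lambda}\sm(-i\nabla)f(s)\,ds\Bigr\|_{L^2(\An_R)}\lsm(RR')^{\frac12+C\delta}\bigl([f]_2+[f]_1^{1/2}[f]_2^{1/2}\bigr).
\]
\end{lem}

\begin{proof}
Let $L=\max(R,R')$. We split the range of $\tau=t-s$ into $[0,L]$ and dyadic intervals $[S,2S]$ with $S\ge L$. Put
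\[
\lambda_S=C_0S^\delta(L/S+S^{-1/2}),
\]
where $C_0$ is large. Suppose that $\lambda_S\le1$, $|\xi|\sim\lambda\ge\lambda_S$ and $|x-y|\le4L$. Then the phase $(x-y)\cdot\xi-\tau\jxi$ has gradient $\gtrsim S\min(\lambda,1)$. Each integration by parts gains $(S\lambda\min(\lambda,1))^{-1}\le S^{-2\delta}$. These frequencies contribute $O(S^{-10})$ to the kernel, which is acceptable in all the bounds below. So when $\lambda_S\le1$ we keep only the frequencies $\lambda\le\lambda_S$.

By the dual of \eqref{smooth}, the interval $[0,L]$ contributes $O((R'L)^{1/2}[f]_2)$. An interval with $S\le L^2$ contributes at most a constant times
\[
(R'\min(1,\lambda_S)S)^{1/2}[f]_2\lsm(R'L)^{1/2}L^{\delta}[f]_2 .
\]
For $S>L^2$ we bound the kernel by $\lambda_S^{d+1}$. These intervals contribute
\[
\sum_{S>L^2}(RR')^{\frac d2}\lambda_S^{d+1}S\,[f]_2\lsm(RR')^{\frac d2}L^{1-d+C\delta}[f]_2\le(R'L)^{\frac12}L^{C\delta}[f]_2 .
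\]
Altogether
\begin{align}\label{lin1}
D\lsm(R'L)^{1/2}L^{C\delta}[f]_2 .
\end{align}
This proves the lemma if $R'<16R$.

Now let $R'\ge16R$. For $\tau\le R'/8$ we have $|x-y|\ge R'/2\ge4\tau$. Integration by parts bounds the kernel by $R'^{-d-1}$, so this range contributes $O([f]_1)$. For $\tau\ge R'/8$, \eqref{disp} shows that the piece at frequency $\lambda$ maps $L^1$ to $L^2(\An_R)$ with norm $\lsm\lambda\langle\lambda\rangle^{-5}R/\tau$. Hence
\[
D\lsm R\Bigl(1+\sum_{S\ge R'}\min(1,\lambda_S)\Bigr)[f]_1\lsm R\,R'^{C\delta}[f]_1 .
\]
The geometric mean of this bound and \eqref{lin1} gives the lemma.
\end{proof}

\begin{proof}[Proof of \eqref{X2}]
Let $\cZ=\bigl(\sum_{i<j}\Omega_{ij}^2+d-1\bigr)^{M/2}$. This operator is elliptic of order $M$ on each sphere, so
\begin{align}\label{ell}
\|\Omega^{\le M}V\|_{L^2(\An_R)}\lsm\|\cZ V\|_{L^2(\An_R)}+\|V\|_{L^2(\An_R)}.
\end{align}
It is symmetric and annihilates constant vector fields. Therefore $g=\cZ\cL$ has integral zero, and $g=\nabla\cdot F_0$ with
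\[
\hat F_0(\xi)=-i\zeta(\xi)\int_0^1(\nabla\hat g)(s\xi)\,ds-i(1-\zeta(\xi))|\xi|^{-2}\,\xi\otimes\hat g(\xi).
\]
Here $\zeta$ is a cutoff equal to $1$ near $0$. The formula shows that $\|\jx^5\Lambda^{10}F_0\|_{L^2}\lsm X_1$. We now have
\[
(\partial_t+i\Lambda)\cZ V=\Pi\nabla\cdot(\cZ F+F_0).
\]
We apply Lemma \ref{lem_lin} with the multiplier $\Lambda^{-10}\Pi\nabla\cdot$ and with the restriction $f$ of $\Lambda^{10}(\cZ F+F_0)$ to $\An_{R'}$. By Lemma \ref{lem_nf} and \eqref{env},
\[
[f]_2\lsm(X_1+X^2)R'^{\sigma-2a+C\delta},\qquad [f]_1\lsm(X_1+X^2)R'^{\sigma-a+C\delta}.
\]
Since $\frac12+\sigma-\frac32a=-0.03$, the sum over $R'$ converges. Thus
\[
\|\cZ V(t)\|_{L^2(\An_R)}\lsm\eps+(X_1+X^2)R^{\frac12+C\delta}.
\]
Together with \eqref{ell}, \eqref{energy} and the bound for $V-U$, this gives \eqref{X2}.
\end{proof}

\begin{proof}[Proof of \eqref{X3}]
For $R\le4$ the bound follows from \eqref{Upt}. Let $R>4$ and $|I|\le R$, and write $X''=X'+X^2$. Let $f$ be a Cartesian component of $\Omega^\beta V$ with $|\beta|\le2$. Put $f'=-i\Lambda f$ and $G=(\partial_t+i\Lambda)f$, so that
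\[
\partial_tf=f'+G,\qquad \partial_tf'=(\Delta-1)f-i\Lambda G .
\]
By \eqref{U2} and Lemmas \ref{lem_calc} and \ref{lem_nf},
\[
\Omega^{\le2}f,\ f'=O_2(X''),\qquad G,\ \Lambda G=O_2(X^2u^2+X_1R^{-1}).
\]

We use polar coordinates $x=r\omega$. Let $(\tilde f,\tilde f')=\zeta(r/R)r^{(d-1)/2}(f,f')$, where $\zeta\in C_c^\infty(0,\infty)$ equals $1$ on $[\frac12,2]$. We have
\[
r^{\frac{d-1}2}\Delta f=\Bigl(\partial_r^2+r^{-2}\bigl(\Delta_\omega-\tfrac{(d-1)(d-3)}4\bigr)\Bigr)\bigl(r^{\frac{d-1}2}f\bigr).
\]
So for each $\omega$ the pair $(\tilde f,\tilde f')$ solves the one dimensional Klein-Gordon system. Its source comes from $G$ and $\Lambda G$, from the cutoff, and from the $r^{-2}$ term. The last two are $O_2(X''R^{-1})$. By \eqref{env}, $\int_Iu(t,R)^2dt\lsm1$. Hence the source has norm $\lsm X''R^{C\delta}$ in $L^1(I;L^2_\omega(H^1_r\times L^2_r))$, and the data at the left end of $I$ obey the same bound.

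By \eqref{stri} and Minkowski's inequality, $\|\tilde f\|_{L^4(I;L^\infty_rL^2_\omega)}\lsm X''R^{C\delta}$. Since $H^2(\mathbb S^{d-1})\subset L^\infty$,
\[
\|V\|_{L^4(I;L^\infty(\An_R))}\lsm X''R^{-\frac12+C\delta}\le X''R^{\frac14-a}.
\]
Finally $|U-V|\lsm X''u$, and \eqref{env} gives the same bound for $U$.
\end{proof}

\section{The equation for the high frequencies}\label{sec_high}

Fix $\lambda\ge1$, and let $A$ be the Fourier multiplier with symbol
\[
A(\xi)=\Bigl(\frac{\jxi}{\lambda+\jxi}\Bigr)^N .
\]
It acts like $\lambda^{-N}\Lambda^N$ below the frequency $\lambda$. Since $A\le1$, the function $AU$ is controlled by the conserved energy. All estimates below are uniform in $\lambda$. We have
\begin{align}\label{Abd}
|\partial^\alpha A(\xi)|\lsm A(\xi)\jxi^{-|\alpha|},\qquad A(\xi+\eta)\le A(\xi)(1+|\eta|/\jxi)^N .
\end{align}
Set $\theta=\jx^{1/100}u$. By \eqref{env} and \eqref{Nbd}, for $|\alpha|\le k$ and $|I|\le\jx$,
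\begin{align}\label{theta}
\begin{gathered}
|\partial^\alpha U|\lsm X\theta,\qquad |\partial^\alpha\cN|\lsm X\theta^2,\\
\jx^{-\frac34}\lsm\theta\lsm\jx^{-\frac15},\qquad \int_I\theta^2\,dt\lsm\jx^{-\frac25}.
\end{gathered}
\end{align}
From now on $\|\cdot\|$ is the $L^2$ norm and $\langle f,g\rangle=\int f\cdot\bar g\,dx$.

We first describe the calculus that we need. A \emph{weight} is a positive function $\omega$ with $|\partial_x^\alpha\omega|\lsm\jx^{-|\alpha|}\omega$ and $\omega(x)\lsm\omega(y)\langle x-y\rangle^{20}$. Let $S^\nu(\omega)$ be the class of matrix symbols with
\[
|\partial_x^\alpha\partial_\xi^{\alpha'} q(x,\xi)|\lsm\omega(x)\jxi^{\nu-|\alpha'|}.
\]
Let $S^\nu_{\rm sl}(\omega)$ be the subclass of slowly varying symbols, for which each $\partial_x$ gains a factor $\jx^{-1}$. We write $\Op(q)=q(x,D)$ and use the following facts from \cite[Sections 18.4--18.6]{Ho}.
\begin{itemize}
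\item If $q\in S^0(\omega)$ and $\omega'$ is a weight, then $\|\omega'\Op(q)f\|\lsm\|\omega\omega'f\|$.
\item The symbol of a composition is the product of the symbols, and the symbol of an adjoint is the adjoint symbol, up to a remainder one order lower. For slowly varying symbols the remainder also gains $\jx^{-1}$, and the expansion can be continued.
\item If $q\in S^0_{\rm sl}(\omega^2\jx)$ is Hermitian and nonnegative, then
\begin{align}\label{garding}
\re\langle\Op(q)f,f\rangle\ge-C\|\omega f\|\,\|\omega\Lambda^{-1}f\| .
\end{align}
This is the sharp G\aa rding inequality for the metric $\jx^{-2}dx^2+\jxi^{-2}d\xi^2$, applied to $\omega^{-2}\jxi q$.
\end{itemize}

An \emph{amplitude} of order $\nu$ and weight $\omega$ is a smooth function $\beta(x,\eta,\xi)$ with
\[
|\partial_x^\alpha\partial_\xi^{\alpha'}\partial_\eta^{\alpha''}\beta|\lsm\omega\jx^{-|\alpha|}\jxi^{\nu-|\alpha'|}\jeta^{C},
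\]
where the exponent $C$ may depend on $\alpha,\alpha',\alpha''$ but not on $N$. By \eqref{phase} and Peetre's inequality, $1/\Phi_{\iota+}$ and $1/\Phi_{\iota-}$ are amplitudes of weight $1$ and of orders $0$ and $-1$. Define the symbol
\[
\beta[f](x,\xi)=(2\pi)^{-d}\int e^{ix\cdot\eta}\beta(x,\eta,\xi)\hat f(\eta)\,d\eta .
\]
If sufficiently many derivatives of $f$ are bounded by a weight $\omega'$, integration by parts shows that $\beta[f]\in S^\nu(\omega\omega')$. For slowly varying $q$ we have
\begin{align}\label{comp}
\begin{aligned}
\Op(\beta[f])\Op(q)&=\Op\bigl((\beta\#q)[f]\bigr),\\
\Op(q)\Op(\beta[f])&=\Op\bigl((q(x,\xi+\eta)\#\beta)[f]\bigr),
\end{aligned}
\end{align}
where $\#$ is the composition of symbols for fixed $\eta$. Both compositions are amplitudes. They equal the pointwise products, up to amplitudes which are one order lower and gain $\jx^{-1}$.

Each of these facts involves finitely many seminorms, and we use them a fixed number of times, for symbols of bounded order. The number of derivatives of $U$ and $\cN$ required is therefore independent of $N$. This is the last condition on $k$. For symbols which depend on the solution, membership in a class refers only to the seminorms that are used.

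A symbol, or its operator, is called \emph{admissible} of order $\nu$ if the symbol equals $q_0+q_1+q_2$, where
\begin{itemize}
\item $q_0$ has order $\nu$, is of Schwartz class in $x$, and is independent of $t$ and $U$;
\item $q_1$ is a finite sum of symbols $\beta[U_j^\pm]$, with amplitudes $\beta(\eta,\xi)$ of order $\nu$;
\item $q_2\in S^\nu(X\theta^2)$.
\end{itemize}
Such a symbol lies in $S^\nu(\theta)$. Compositions of admissible operators with each other, or with smooth Fourier multipliers, are admissible. A commutator with $\Lambda$ does not raise the order. Let $z=(\rho,v)$. By Taylor's formula, a smooth function of $(z,\nabla z)$ vanishing at zero is admissible of order $0$. So is a smooth function of $(x,z,\nabla z)$ of Schwartz class in $x$.

Let $Y=\Lambda E$ and $c=\sqrt{p'(n)}$, and define
\[
w=\sqrt n\,Av+i\sqrt{h'(n)}\,AY,\qquad P=\tfrac12(c\Lambda+\Lambda c)-i\bigl(v\cdot\nabla+\tfrac12\nabla\cdot v\bigr).
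\]
The operator $P$ is scalar and symmetric, and $P-\Lambda$ is admissible of order $1$. Also $|w|\sim|AU|$ pointwise, so $\|w\|\lsm\eps$. The aim of this section is the following equation.

\begin{prop}\label{prop_w}
There are admissible operators $Q_\pm$ of order $0$ such that
\begin{align}\label{eqw}
\partial_tw+iPw=Q_+w+Q_-\bar w+i\sqrt{h'(n)}\,f_0 ,
\end{align}
where $\hat f_0$ is supported in $|\xi|\le2$ and $\|\theta^{-1}f_0\|\lsm\eps\lambda^{-N}$.
\end{prop}

We write $\equiv$ for equality modulo admissible operators of order $0$ applied to $AU$ and $A\bar U$. We need a paralinearization lemma.

\begin{lem}\label{lem_para}
Let $\Psi(x,z)$ be the sum of a localized function and a smooth function of $z$ which is $O(|z|^2)$. Let $\sm(D)$ be a smooth Fourier multiplier of order $1$. Then
\[
A\,\sm(D)\Psi(x,z)\equiv\partial_z\Psi(x,z)\cdot\sm(D)Az .
\]
\end{lem}

\begin{proof}
Let $1=\sum_{j\ge0}\varphi_j(\xi)$ be an inhomogeneous dyadic partition. Put $z_j=\varphi_j(D)z$ and $z_{<j}=\sum_{i<j}z_i$. Meyer's telescoping identity \cite{Me} gives $\Psi(x,z)=\Op(q)z$, with
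\[
q(x,\xi)=\sum_j\varphi_j(\xi)\int_0^1\partial_z\Psi(x,z_{<j}+sz_j)\,ds .
\]
Taylor expansion shows that $q$ is admissible of order $0$. Its part $q_0$ is $\partial_z\Psi(x,0)$. As a function of $z$, its part $q_1$ has amplitudes which are constant multiples of
\[
\beta_0(\eta,\xi)=\sum_j\varphi_j(\xi)\Bigl(\sum_{i<j}\varphi_i(\eta)+\tfrac12\varphi_j(\eta)\Bigr).
\]

We make two observations. First, $q-\partial_z\Psi(x,z)$ is admissible of order $-1$. This holds because $\beta_0-1$ is supported in $\jxi\lsm\jeta$, and $\partial^\alpha(z-z_{<j}-sz_j)=O(2^{-j}X\theta)$ for $|\alpha|<k$. Second, $(1-\jxi^{-2}\Delta_x)^Nq$ is admissible of order $0$, with no further derivatives of $z$ required. This holds because $\beta_0$ is supported in $|\eta|\lsm\jxi$, and $z_{<j}+sz_j$ has frequency $\lsm2^j$.

By the fundamental theorem of calculus, $A\,\sm(D)\Op(q)A^{-1}$ has the symbol
\[
q\,\sm+\mathsf a(D_x,\xi)\cdot D_xq,\qquad \mathsf a(\eta,\xi)=\frac1{A(\xi)}\int_0^1\nabla(A\sm)(\xi+s\eta)\,ds .
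\]
By \eqref{Abd}, $(1+|\eta|^2/\jxi^2)^{-N}\mathsf a$ is an amplitude of order $0$. The second observation therefore shows that $\mathsf a(D_x,\xi)\cdot D_xq$ is admissible of order $0$. The first allows us to replace $q\,\sm$ by $\partial_z\Psi\,\sm$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_w}]
Let $\chi(\xi)$ be a smooth radial function which vanishes for $|\xi|\le1$ and equals $1$ for $|\xi|\ge2$. Put
\[
f_0=-A\Lambda(1-\chi(D))\Pi((n-1)v).
\]
The weight $\theta^{-2}$ is nondecreasing in $|x|$, and $\jx^{-3/2}\theta^{-2}$ is nonincreasing. It is thus a Muckenhoupt $A_2$ weight, uniformly in $t$. Since $|n-1|\lsm\theta$, \eqref{energy} gives $\|\theta^{-1}f_0\|\lsm\eps\lambda^{-N}$.

We apply $A$ to \eqref{eqU} and use Lemma \ref{lem_para} with the multipliers $\nabla$ and $\Lambda\chi(D)\Pi$. Because $v$ and $E$ are gradients,
\[
v_j\nabla Av_j=v\cdot\nabla Av,\qquad \nabla\rho=-\Lambda Y+\Lambda^{-1}Y,\qquad \Lambda\partial_i\partial_j\Delta^{-1}\rho=\partial_jY_i .
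\]
We obtain
\[
(\partial_t+v\cdot\nabla)Av\equiv h'(n)\Lambda AY,\qquad (\partial_t+v\cdot\nabla)AY\equiv-n\Lambda Av+f_0 .
\]
Multiply the first equation by $\sqrt n$ and the second by $i\sqrt{h'(n)}$, and add. The material derivatives of these two factors, and their commutators with $\Lambda$, are admissible of order $0$. Since $c^2=nh'(n)$, we get
\[
(\partial_t+v\cdot\nabla+ic\Lambda)w\equiv i\sqrt{h'(n)}\,f_0 .
\]
Finally, $iP-v\cdot\nabla-ic\Lambda$ is admissible of order $0$, and $AU-w$ is a combination of $w$ and $\bar w$ with admissible coefficients.
\end{proof}

\section{A priori energy estimates for the high frequencies}\label{sec_energy}

We now show that little energy is found at high frequency near the origin, at any time.

\begin{prop}\label{prop_high}
For all $\lambda\ge1$ and $t_0\in[0,T_*]$,
\[
\|\jx^{-1}AU(t_0)\|\lsm\eps\lambda^{-N/10}.
\]
\end{prop}

This implies \eqref{X1}. Indeed, $P_\lambda A^{-1}$ is a multiplier of order $0$, uniformly in $\lambda\ge1$. Hence $\|\jx^{-1}P_\lambda U\|\lsm\eps\lambda^{-N/10}$, and we can sum because $N_1<N/10$. The frequencies below $1$ are controlled by \eqref{energy}.

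The proof of Proposition \ref{prop_high} uses a weight in phase space, which we build in two lemmas. The first is a version of Doi's lemma \cite{Doi}. It is the only place where nontrapping is used.

\begin{lem}\label{lem_esc}
There is a real function $g(x,\xi)$, homogeneous of degree $0$ in $\xi$, with $|\partial_x^\alpha\partial_\xi^{\alpha'} g|\lsm\jx^{-|\alpha|}|\xi|^{-|\alpha'|}$ and $\sH g\ge\jx^{-5/4}$.
\end{lem}

\begin{proof}
We have $\sH(x\cdot\hat\xi)=1+O(\jx^{-10})$. Choose $\varphi\in C_c^\infty(\R^d)$ such that $\sH(x\cdot\hat\xi)+\varphi\ge\frac34$. A ray which leaves a large ball never returns to it. By nontrapping and compactness, the time a ray spends in the ball is bounded. Hence $g_1=-\int_0^\infty\varphi(x(s))\,ds$ is smooth and bounded, and $\sH g_1=\varphi$. If $\zeta$ is a cutoff equal to $1$ near $0$ and $R_1$ is large, then
\[
g_2=x\cdot\hat\xi+\zeta(x/R_1)g_1\qquad\text{satisfies}\qquad \sH g_2\ge\tfrac12 .
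\]

For $L\ge1$ let $r=(L^2+|x|^2)^{1/2}$, $j=r^{-1}(2-(L/r)^{1/4})$ and $g=jg_2$. In the region where $g_2=x\cdot\hat\xi$,
\begin{align*}
\sH g&=j\Bigl(1-\frac{(x\cdot\hat\xi)^2}{r^2}\Bigr)+\frac{L^{1/4}}{4r^{5/4}}\frac{(x\cdot\hat\xi)^2}{r^2}+O(\jx^{-10}r^{-1})\\
&\ge r^{-1}\bigl(\tfrac14\jx^{-1/4}-C\jx^{-10}\bigr).
\end{align*}
This is at least $\frac18r^{-1}\jx^{-1/4}$ for $|x|\ge R_2$, where $R_2$ does not depend on $L$. For $|x|\le R_2$ we have $\sH g\ge(2r)^{-1}-CL^{-3}$, which is positive if $L$ is large. A large multiple of $g$ has the required properties.
\end{proof}

Fix $t_0$. For $0\le t\le t_0$ put
\[
T=\lambda^N,\qquad \tau=t_0-t,\qquad \ell=(T^2+\tau^2+|x|^2)^{1/2},
\]
and define the weights
\[
\mu=\frac{T^2}{\ell^2},\qquad \mu_*=\frac{T^2+|x|^2}{\ell^2},\qquad \varpi=\theta^2+\jx^{-5/4},\qquad \Theta=(\mu_*\varpi)^{1/2}.
\]
Let $q_0^\pm$ be the parts of the symbols of $Q_\pm$ which do not depend on $U$. Let
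\[
\mathsf D=\partial_t+\bar c\,\frac{\xi}{\jxi}\cdot\nabla_x-\jxi\nabla\bar c\cdot\nabla_\xi .
\]
Choose a smooth function $\chi_1(\xi)\in[0,1]$ which vanishes for $|\xi|\le3$ and equals $1$ for $|\xi|\ge4$.

\begin{lem}\label{lem_m}
There are $c_1>0$ and a real scalar symbol $m\in S^0_{\rm sl}(\mu_*)$, supported in $|\xi|\ge3$, such that $m\ge c_1\chi_1\mu$, $\partial_tm\in S^0_{\rm sl}(\mu_*\theta)$ and
\[
-\mathsf Dm-m\bigl(q_0^++(q_0^+)^*\bigr)=\mathsf d\quad\text{modulo }S^{-1}(\Theta^2).
\]
Here $\mathsf d\in S^0_{\rm sl}(\mu_*\theta)$ is Hermitian and $\mathsf d\ge c_1\chi_1\mu\varpi$. All bounds are uniform in $t_0$ and $\lambda$.
\end{lem}

\begin{proof}
Let $\psi$ be smooth and nondecreasing, equal to $0$ on $(-\infty,\frac1{20}]$ and to $1$ on $[\frac1{10},\infty)$. For $|\xi|\ge3$ set
\[
y=x\cdot\hat\xi+\frac\tau2,\qquad m_1=1-\psi\Bigl(\frac y\ell\Bigr)\frac{y^2}{T^2+y^2}.
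\]
Let $\mathsf D_0=\partial_t+\jxi^{-1}\xi\cdot\nabla_x$. Then $\mathsf D_0y\ge\frac25$ and $|\mathsf D_0\ell|\le\sqrt2$. Thus $\mathsf D_0(y/\ell)>0$ on the support of $\psi'(y/\ell)$. Since $y>0$ on the support of $\psi(y/\ell)$, we get $\mathsf D_0m_1\le0$.

Clearly $m_1\ge T^2/(T^2+y^2)\gtrsim\mu$. Where $y\ge\ell/10$ we have $m_1=T^2/(T^2+y^2)$ and $y\sim\ell$. Where $y\le\ell/10$ we have $\tau\lsm T+|x|$, so $\mu_*\sim1$. In both regions
\[
|\partial_t^j\partial_x^\alpha\partial_\xi^{\alpha'} m_1|\lsm\mu_*\,\ell^{-j-|\alpha|}|\xi|^{-|\alpha'|}.
\]
The coefficients of $\mathsf D-\mathsf D_0$ decay rapidly in $x$, and $\mu_*\le\jx^2\mu$. Therefore $\mathsf Dm_1\le C\jx^{-2}m_1$.

The bound for $\theta^2$ in \eqref{theta} holds only on average in time. To compensate for this we introduce
\[
g_*(t,x)=\int_0^te^{-(t-s)/\jx}\theta(s,x)^2\,ds .
\]
By \eqref{theta}, $|\partial_x^\alpha g_*|\lsm\jx^{-2/5-|\alpha|}$. Also $\partial_tg_*=\theta^2-g_*/\jx$, and so $\mathsf Dg_*=\theta^2+O(\jx^{-7/5})$.

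With $g$ from Lemma \ref{lem_esc} and a constant $K$, we set
\[
m=\chi_1(\xi)\,m_1\,e^{-Kg-g_*}.
\]
The symbol bounds hold because $\jx^{-1}+\theta^2\lsm\theta$. In $\mathsf Dm$, the terms containing $\nabla\chi_1$ or $\mathsf Dg-\frac{|\xi|}{\jxi}\sH g$ belong to $S^{-1}(\Theta^2)$. What is left is
\[
\mathsf d=\chi_1e^{-Kg-g_*}\Bigl[-\mathsf Dm_1+m_1\Bigl(K\frac{|\xi|}{\jxi}\sH g+\mathsf Dg_*-q_0^+-(q_0^+)^*\Bigr)\Bigr].
\]
The bracket is at least $m_1\bigl(\theta^2+(\frac K2-C)\jx^{-5/4}\bigr)$, with $C$ independent of $K$. We take $K=2C+2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_high}]
We call a quantity \emph{negligible} if it is bounded by a constant times
\[
\|\Theta w\|\bigl(X\|\Theta w\|+\|\Theta\Lambda^{-1}w\|+\eps T^{-1}\|\Theta\|_{L^\infty}\bigr).
\]
The form $\langle\Op(q)w^\pm,w\rangle$ is negligible if $q\in S^0(X\Theta^2)+S^{-1}(\Theta^2)$. So is $\langle\Op(q)f,w\rangle$ if $q\in S^0(\mu_*\theta)$ and $|f|\lsm|f_0|$.

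\texttt{Step 1}. The quadratic energy. Let $\sM=\frac12(\Op(m)+\Op(m)^*)$. The symbol of $\sM-\Op(m)$ lies in $S^{-1}_{\rm sl}(\mu_*\jx^{-1})$. By \eqref{eqw},
\begin{align*}
\frac d{dt}\langle\sM w,w\rangle&=\re\langle\Op(\partial_tm)w,w\rangle+\langle i[P,\sM]w,w\rangle\\
&\quad+2\re\bigl\langle\sM\bigl(Q_+w+Q_-\bar w+i\sqrt{h'(n)}f_0\bigr),w\bigr\rangle .
\end{align*}
The term with $f_0$ is negligible, because $\Op(m)f_0=0$ and $\sqrt{h'(n)}-1\in S^0(\theta)$.

We split the admissible operators $P-\Lambda$ and $Q_\pm$ into their three parts. Since $P$ and $\sM$ are scalar, their commutator has order $0$, and the parts $q_2$ give negligible terms. The part of $P$ independent of $U$ is $\frac12(\bar c\Lambda+\Lambda\bar c)$. Together with $\partial_tm$ it produces the symbol $\mathsf Dm$, modulo $S^{-1}(\mu_*\jx^{-2})$. The parts $q_1$ are composed with $\sM$ by means of \eqref{comp}. By Lemma \ref{lem_m} we obtain, modulo negligible terms,
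\begin{align}\label{E0}
\begin{aligned}
\frac d{dt}\langle\sM w,w\rangle&=-\re\langle\Op(\mathsf d)w,w\rangle+2\re\langle\Op(mq_0^-)\bar w,w\rangle\\
&\quad+\sum_{j,\iota,\iota'}\re\langle\Op(\beta_{j\iota\iota'}[U_j^\iota])w^{\iota'},w\rangle .
\end{aligned}
\end{align}
Each $\beta_{j\iota\iota'}$ is an amplitude of order $0$ and weight $\mu_*$. It depends linearly on $m$, and on time only through $m$. Hence its time derivative is an amplitude of order $0$ and weight $\mu_*\theta$.

\texttt{Step 2}. Corrections. We remove the last two terms of \eqref{E0}. Let $P^+=P$, and define $P^-$ by $P^-\bar w=\overline{Pw}$. Suppose $\Gamma$ has its symbol in $S^0(X\mu_*\theta)+S^{-1}(\mu_*\jx^{-2})$. Since $Q_\pm$ have symbols in $S^0(\theta)$, \eqref{eqw} gives, modulo negligible terms,
\begin{align}\label{Gam}
\frac d{dt}\langle\Gamma w^{\iota'},w\rangle=\bigl\langle(\partial_t\Gamma+iP\Gamma-i\iota'\Gamma P^{\iota'})w^{\iota'},w\bigr\rangle .
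\end{align}

First take $\iota'=-$ and
\[
\Gamma_0=\Op\bigl(imq_0^-/(\bar c\jxi)\bigr).
\]
The operator in \eqref{Gam} then has the symbol $-2mq_0^-$, modulo $S^0(X\Theta^2)+S^{-1}(\Theta^2)$.

Next take
\[
\Gamma_{j\iota\iota'}=\Op(\gamma[U_j^\iota]),\qquad \gamma=i\beta_{j\iota\iota'}/\Phi_{\iota\iota'} .
\]
The amplitude $\gamma$ has weight $\mu_*$. Its order is $0$ if $\iota'=+$ and $-1$ if $\iota'=-$. In \eqref{Gam} we may replace $P^\pm$ by $\Lambda$, with an error in $S^0(X\mu_*\theta^2)$. For $\iota'=+$ this error is a commutator with $P-\Lambda$, whose symbol is scalar and lies in $S^1(\theta)$. For $\iota'=-$ it consists of products of operators of orders $1$ and $-1$. Now use $\partial_tU^\iota=-i\iota\Lambda U^\iota+\cN^\iota$ and \eqref{comp}. The remaining operator has the symbol
\[
(i\Phi_{\iota\iota'}\gamma)[U_j^\iota]+\gamma[\cN_j^\iota]+(\partial_t\gamma+\gamma')[U_j^\iota],
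\]
where $\gamma'$ is an amplitude of order $0$ and weight $\mu_*\jx^{-1}$. The first term equals $-\beta_{j\iota\iota'}[U_j^\iota]$. By \eqref{theta}, the others lie in $S^0(X\mu_*\theta^2)$.

We are led to the modified energy
\[
\cE=\langle\sM w,w\rangle+\re\langle\Gamma_0\bar w,w\rangle+\sum_{j,\iota,\iota'}\re\langle\Gamma_{j\iota\iota'}w^{\iota'},w\rangle .
\]
Its derivative is $-\re\langle\Op(\mathsf d)w,w\rangle$ plus negligible terms. We apply \eqref{garding} to $\mathsf d-c_1\chi_1\mu\varpi$, with $\omega=\Theta$. Since $(1-\chi_1)\mu\varpi\in S^{-1}(\Theta^2)$, we get
\begin{align}\label{E1}
\frac{d\cE}{dt}\le-c_1\|(\mu\varpi)^{1/2}w\|^2+\text{negligible terms}.
\end{align}

\texttt{Step 3}. Absorption of the errors. For any bounded weight $\omega$ and any $\eps'>0$,
\begin{align}\label{low}
\|\omega\Lambda^{-1}w\|\le\eps'\|\omega w\|+C_{\eps'}\,\eps T^{-1}\|\omega\|_{L^\infty}.
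\end{align}
To see this, note that $\|\omega\Lambda^{-1}w\|\lsm\|\omega\Lambda^{-1}AU\|$, and split $AU$ at the frequency $C/\eps'$. Below this frequency $A\lsm_{\eps'}\lambda^{-N}=T^{-1}$, and \eqref{energy} applies.

The negligible terms are therefore at most
\[
C(X+\eps')\|\Theta w\|^2+C_{\eps'}\,\eps^2T^{-2}\|\Theta\|_{L^\infty}^2 .
\]
We have $\Theta^2=\mu\varpi+|x|^2\ell^{-2}\varpi$. If $X$ and $\eps'$ are small, the first part of $\|\Theta w\|^2$ is absorbed in \eqref{E1}. For the second part we use $\|w\|\lsm\eps$. This gives
\[
\frac{d\cE}{dt}\le C\eps^2\Bigl(\sup_x|x|^2\ell^{-2}\varpi+T^{-2}\sup_x\mu\varpi\Bigr).
\]
By \eqref{theta}, $\int_I\sup_{\An_R}\varpi\,dt\lsm R^{-1/4}$ for $|I|\le R$. For each $R$ we cut $[0,t_0]$ into the intervals $jR\le\tau\le(j+1)R$. Then
\begin{align*}
\int_0^{t_0}\sup_x|x|^2\ell^{-2}\varpi\,dt&\lsm\sum_R\sum_{j\ge0}\frac{R^2\cdot R^{-1/4}}{T^2+(1+j)^2R^2}\lsm\sum_R\min\Bigl(1,\frac RT\Bigr)R^{-\frac14}\lsm T^{-\frac14},\\
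\int_0^{t_0}\sup_x\mu\varpi\,dt&\lsm\sum_R\sum_{j\ge0}\frac{T^2\cdot R^{-1/4}}{T^2+(1+j)^2R^2}\lsm T .
\end{align*}
Moreover $|\cE(0)|\lsm\|AU(0)\|^2\le T^{-2}\|\Lambda^NU(0)\|^2$. We conclude that
\begin{align}\label{E2}
\cE(t_0)\le C\eps^2T^{-1/4}.
\end{align}

\texttt{Step 4}. Coercivity. At $t=t_0$ we have $\mu_*=1$ and $\mu\ge\jx^{-2}$. Let $\omega^2=\mu+\jx^{-1/5}$, so that $\omega^2\le3\mu+T^{-1/5}$. The corrections in $\cE$ have symbols in $S^0(X\omega^2)+S^{-1}(\omega^2)$. We apply \eqref{garding} to $m-c_1\chi_1\mu$ and then use \eqref{low}:
\[
c_1\|\mu^{1/2}w\|^2\le\cE(t_0)+C(X+\eps')\|\omega w\|^2+C_{\eps'}\,\eps^2T^{-2}.
\]
Here $\|\omega w\|^2\le3\|\mu^{1/2}w\|^2+C\eps^2T^{-1/5}$. For small $X$ and $\eps'$, \eqref{E2} yields
\[
\|\jx^{-1}w(t_0)\|^2\lsm\eps^2T^{-1/5}=\eps^2\lambda^{-N/5}.
\]
This proves Proposition \ref{prop_high}, and with it Proposition \ref{prop_main}.
\end{proof}

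\section{Existence of the smooth solution and scattering of the radiation}\label{sec_end}

\begin{proof}[Proof of Theorem \ref{thm1}]
By the local theory and Sobolev's inequality in polar coordinates, $X$ is finite and continuous as a function of $T_*$. For $T_*=0$ we have $X\lsm\eps$. As long as $X$ is below the threshold of Proposition \ref{prop_main} and $|\rho|\le\frac12\inf\bar n$, the estimates \eqref{X1}--\eqref{X3} give $X\le C\eps+CX^2$. Also $|\rho|\le CX$ by \eqref{Upt}. If $\eps_0$ is small, continuity shows that $X\le2C\eps$ on the whole interval of existence. Then \eqref{energy} and \eqref{Upt} give \eqref{bound}, and the continuation criterion shows that the solution is global.
\end{proof}

For Theorem \ref{thm2} we use the decomposition into incoming and outgoing waves due to Enss \cite{En}. A decomposition into radiation and a weakly bound part was obtained for semilinear Schr\"odinger equations by Tao \cite{Tao}.

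\begin{proof}[Proof of Theorem \ref{thm2}]
By Lemma \ref{lem_nf}, $V$ is bounded in $L^2$ and $\|V-U\|_{L^2(|x|\ge\kappa t)}\to0$. So we may work with $V$. The source $G=\nabla\cdot F+\cL$ is bounded in $L^2$. By \eqref{env}, for every $c_2>0$,
\begin{align}\label{G}
\int_0^S\|G(s)\|_{L^2(|x|\ge c_2S)}\,ds\lsm_{c_2}S^{-2/5},\qquad S\ge1 .
\end{align}
Let $U_+$ be a weak limit of $e^{it_l\Lambda}V(t_l)$ along a sequence $t_l\to\infty$. Put $W(t)=V(t)-e^{-it\Lambda}U_+$.

Fix $0<\kappa'<\kappa/3$ and a finite partition $1=\chi_0+\sum_{j\ge1}\chi_j$ by symbols of order $0$. We require that $\chi_0$ be supported in $|\xi|\le\kappa'$, and that each other $\chi_j$ be supported away from $0$, within an angle $\pi/6$ of a unit vector $e_j$.

Let $j\ge1$ and $\mathcal C_\pm=\{|x|\ge\kappa t,\ \pm e_j\cdot x\ge0\}$. If $x\in\mathcal C_\pm$, $s\ge0$, $\pm(s-t)\ge0$ and $\xi\in\operatorname{supp}\chi_j$, then
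\[
|x+(s-t)\xi/\jxi|\ge2c_2(|x|+t+s)
\]
for some $c_2>0$. By integration by parts, the kernel of $e^{-i(t-s)\Lambda}\chi_j(D)\Pi$ at $(x,y)$ is $O((|x|+t+s)^{-10})$ when $|y|\le c_2(t+s)$. For larger $|y|$ we use \eqref{G} and boundedness on $L^2$.

On $\mathcal C_+$ we apply Duhamel's formula on $[t,t_l]$ and let $l\to\infty$. This gives $\|\chi_j(D)W(t)\|_{L^2(\mathcal C_+)}\to0$. On $\mathcal C_-$ we use
\begin{align}\label{duh}
W(t)=\Pi\Bigl(e^{-it\Lambda}(V(0)-U_+)+\int_0^te^{-i(t-s)\Lambda}G(s)\,ds\Bigr).
\end{align}
The same kernel bound, with $s=0$ for the first term, gives $\|\chi_j(D)W(t)\|_{L^2(\mathcal C_-)}\to0$.

For $\chi_0$ the singularity of $\Pi$ needs care. By \eqref{duh}, $\chi_0(D)W=\Pi W_0$, where $W_0$ is $\chi_0(D)$ applied to the expression in parentheses. The argument just given, without $\Pi$, shows that $\|W_0(t)\|_{L^2(|x|\ge3\kappa't)}\to0$. Hence $\chi_0(D)W$ differs by $o(1)$ in $L^2$ from
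\[
W_1=\Pi(1_{|x|\le3\kappa't}W_0).
\]
In particular $\|W_1\|\le C\eps+o(1)$. The components of $W_1$ are harmonic and square integrable in $|x|>3\kappa't$. Their expansions in spherical harmonics contain only the powers $|x|^{-j}$ with $j\ge2$. Therefore
\[
\|W_1\|_{L^2(|x|\ge\kappa t)}\le(3\kappa'/\kappa)^{1/2}\|W_1\| .
\]
We have shown that $\limsup_{t\to\infty}\|W(t)\|_{L^2(|x|\ge\kappa t)}\lsm\eps(\kappa'/\kappa)^{1/2}$. Letting $\kappa'\to0$ proves the convergence.

For uniqueness, recall that by stationary phase $\|e^{-it\Lambda}f\|_{L^2(|x|\ge\kappa t)}$ tends to the $L^2$ norm of the part of $f$ with $|\xi|/\jxi\ge\kappa$. If this vanishes for every $\kappa>0$, then $f=0$.
\end{proof}

\end{document}
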